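\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\DeclareMathOperator{\re}{Re}
\def\D{\mathbb D}\def\R{\mathbb R}\def\Z{\mathbb Z}
\def\d{{\rm d}}\def\e{{\rm e}}\def\ii{{\rm i}}
\def\SL{\mathrm{SL}}
\def\AP{\mathrm{AP}^{\mathrm{Schur}}_{p,\mathrm{cb}}}
\newcommand{\proof}{\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{On Schur multipliers on $\SL_3(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}\footnote{Keywords: Schur multipliers, difference operators,
approximation properties, higher rank lattices}
In this note we prove that $\SL_3(\R)$ and its lattices have the property of
completely bounded approximation by Schur multipliers on the Schatten class
$S^p$ for $4/3\le p\le 4$. Lafforgue and de la Salle showed that the property
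fails for all other $p$, so the range is exact. The proof rests on an $S^4$
estimate for the logarithm of a difference operator defined by a matrix
coefficient.
\end{abstract}

{\bf 1. Introduction.}

Let $G=\SL_3(\R)$ and $K=\mathrm{SO}(3)$. We write $\|g\|$ for the operator
norm of $g\in G$ and $\|A\|_p$ for the Schatten norm of a matrix $A$. A kernel
$m$ on a product $E\times E'$ acts on matrices by entrywise multiplication, and
we put
$$
 \|m\|_{(p)}=\sup\big\{\|(m(x_i,y_j)A_{ij})\|_p:\ \|A\|_p\le1\big\}.
$$
The supremum also runs over all finite families $x_i\in E$, $y_j\in E'$, with
repetitions allowed. This norm is submultiplicative and invariant under complex
conjugation. It does not increase under separate substitutions in $x$ and $y$,
and $\|a(x)b(y)\|_{(p)}\le\sup|a|\sup|b|$. Duality and interpolation give
\begin{equation}\label{eq:interp}
 \|m\|_{(p)}\le\|m\|_{(4)},\qquad 4/3\le p\le4 .
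\end{equation}

For a continuous function $\phi$ on a locally compact group $H$, we let
$\|\phi\|_{(p)}$ be the norm of the kernel $\phi(x^{-1}y)$. It equals the
completely bounded norm of the corresponding Schur multiplier on $S^p(L^2(H))$,
see \cite[Theorem 1.19]{LS}, and it is dominated by the norm of the Fourier
algebra $A(H)$. Following Lafforgue and de la Salle \cite{LS}, we say that $H$
has the {\em property of completely bounded approximation by Schur multipliers
on $S^p$}, or $\AP$, if there is a net $\phi_\alpha\in A(H)$ such that
$$
 \phi_\alpha\to1\ \text{ uniformly on compact sets},\qquad
 \sup\nolimits_\alpha\|\phi_\alpha\|_{(p)}<\infty .
$$
For $p=\infty$ this is weak amenability, and for $p=2$ it always holds. It is
proved in \cite{LS} that $G$ and its lattices fail $\AP$ when $p>4$ or $p<4/3$.
The remaining exponents were left undecided. To our knowledge, no simple Lie
group of higher rank was known to have $\AP$ for any $p\ne2$. The problem is
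discussed in \cite{Sa1,Par} and is recorded as open in \cite{GLP}.

Our argument has a parallel in the multiplier theorem of Ruzhansky and Wirth
\cite{RW13,RW15} for compact Lie groups. They attach difference operators to a
finite-dimensional representation $\xi_0$, by multiplying convolution kernels
by the entries of $\xi_0-\mathrm I$. Since $\xi_0$ is multiplicative, these
operators obey a Leibniz rule with finitely many terms. We work with
the standard representation of $G$. In projective coordinates, and up to a
factor of the form $a(x)b(y)$, its matrix coefficients become
$$
 \eta(x,y)=x_2+y_2+x_1y_1,\qquad x,y\in[-1,1]\times\R .
$$
We denote by $\D$ the operator of entrywise multiplication by $\eta$. For a
product of four matrices the Leibniz rule for $\D$ has a single correction term:
\begin{equation}\label{eq:Leibniz}
 \eta(x,y)-\eta(x',y)+\eta(x',y')-\eta(x,y')=XY,
\end{equation}
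where $X=x_1-x_1'$ and $Y=y_1-y_1'$. We apply this rule to the resolvents of
$\D$, and build the multipliers from its logarithm. Below, $C$ denotes absolute
constants.

\bigskip
{\bf 2. Main results.}

\begin{theorem}\label{thm:main}
There are compactly supported functions $\phi_R\in A(G)$, $R\ge1$, which tend
to $1$ uniformly on compact sets as $R\to\infty$ and satisfy
$\|\phi_R\|_{(p)}\le C$ for all $R\ge1$ and all $4/3\le p\le4$.
\end{theorem}

The restrictions of $\phi_R$ to a lattice are finitely supported and obey the
same bound. Together with the negative result of
\cite[Theorems E and 2.5]{LS} recalled above, this gives the full answer for $G$.

\begin{corollary}\label{cor:main}
Let $H$ be $\SL_3(\R)$ or a lattice in it, for example $\SL_3(\Z)$, and let
$1\le p\le\infty$. Then $H$ has $\AP$ if and only if $4/3\le p\le4$.
\end{corollary}

Theorem~\ref{thm:main} is deduced from the following estimate. For $a>0$ and
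$\omega\in\R$ put
$$
 L_a(\omega)=\int_a^1\frac{\d s}{s+\ii\omega}
 =\log\frac{1+\ii\omega}{a+\ii\omega}.
$$

\begin{theorem}\label{thm:log}
For all $a>0$ we have $\|L_a(\eta)\|_{(4)}\le C(1+|\log a|)$.
\end{theorem}

Since $L_a(0)=-\log a$, the norm on $S^4$ has the same order as the supremum of
the symbol. Any further unbounded factor would be too large for our application.

\bigskip
{\bf 3. Quadrilinear estimates.}

In Sections 3 and 4 we fix two finite families of points in $[-1,1]\times\R$,
and use them to index rows $x$ and columns $y$. No constant depends on these
families. We write $F(\D)$ for entrywise multiplication by $F(\eta)$, and
$$
 T_s=s(s+\ii\D)^{-1},\qquad s>0 .
$$
For intervals $I,J$, let $P_I$ be the projection onto the rows with $x_1\in I$,
and $Q_J$ the projection onto the columns with $y_1\in J$. For any mutually
orthogonal projections $P_k$ we have
\begin{equation}\label{eq:pinch}
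 \sum\nolimits_k\|P_kA\|_4^4=\sum\nolimits_k\|P_kAA^*P_k\|_2^2\le\|A\|_4^4,
\end{equation}
and likewise for projections on the right.

\begin{lemma}\label{lem:block}
$\|P_I(T_sA)Q_J\|_4\le C(1+|I||J|/s)^{1/2}\|P_IAQ_J\|_4$.
\end{lemma}

\proof Let $\mu\in\R$, $\alpha\in I$ and $\beta\in J$. The kernel
$\e^{\ii\mu\eta}$ differs from $\e^{\ii\mu(x_1-\alpha)(y_1-\beta)}$ by unimodular
factors which depend only on $x$ or only on $y$. If $|\mu||I||J|\le1$, the
exponential series shows that it has norm at most $\e$ on the block
$I\times J$. In general we cut $I$ into $n\le1+|\mu||I||J|$ intervals $I_k$
with $|\mu||I_k||J|\le1$. For $B=P_IB$ we have
$\|B\|_4^2=\|B^*B\|_2\le\sum_k\|P_{I_k}B\|_4^2$, so the norm on the block is at
most $\e\sqrt n$. It remains to use
$T_s=\int_0^\infty s\e^{-s\mu}\e^{-\ii\mu\D}\,\d\mu$. \qed

For a function $\Theta$ on $[-2,2]^2$, and with $X,Y$ as in \eqref{eq:Leibniz},
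define
$$
 \Lambda[\Theta](B_1,B_2,B_3,B_4)=\sum_{x,x',y,y'}\Theta(X,Y)\,
 (B_1)_{xy}\,\overline{(B_2)_{x'y}}\,(B_3)_{x'y'}\,\overline{(B_4)_{xy'}} .
$$
Thus $\Lambda[1](B,B,B,B)=\|B\|_4^4$. Let $\langle\Theta\rangle_s$ be the least
constant such that
$$
 |\Lambda[\Theta](B_1,B_2,B_3,B_4)|\le\langle\Theta\rangle_s
 \prod\nolimits_{k=1}^4\|A_k\|_4
$$
whenever $B_k=A_k$ for all $k$, and also whenever one of these four arguments,
in any position, is replaced by $T_sA_k$. This is a seminorm in $\Theta$.

\begin{lemma}\label{lem:bump}
Let $\rho,s>0$. Assume that for each $|Y|\le2$ the function $\Theta(\cdot,Y)$
belongs to $C^2(\R)$, vanishes for $|X|\ge2\rho$, and satisfies
$$
 |\rho^j\partial_X^j\Theta(X,Y)|\le\frac{s}{s+\rho|Y|},\qquad j=0,1,2 .
$$
Then $\langle\Theta\rangle_s\le C$.
\end{lemma}

\proof Let $c$ be a bounded function, $\xi\in\R$ and
$U=\mathrm{diag}(\e^{\ii\xi x_1})$. Then
$$
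 \Lambda[\e^{\ii\xi X}c(Y)](B_1,\dots,B_4)
 =\sum\nolimits_{y,y'}c(y_1-y_1')\,(B_4^*UB_1)_{y'y}\,(B_2^*U^*B_3)_{yy'} .
$$
By the Cauchy--Schwarz and H\"older inequalities, this is at most
$\sup|c|\prod\|B_k\|_4$ in modulus.

Write $\Theta=\sum_{l\ge0}\Theta_l$, where $\Theta_0$ is the restriction of
$\Theta$ to $\rho|Y|\le s$, and $\Theta_l$, $l\ge1$, is its restriction to
$2^{l-1}s<\rho|Y|\le2^ls$. Fourier inversion in $X$ gives
$\Theta_l=\int\e^{\ii\xi X/\rho}c_{l,\xi}(Y)\,\d\xi$ with
$|c_{l,\xi}|\le C2^{-l}(1+\xi^2)^{-1}$. Hence, for arbitrary matrices,
\begin{equation}\label{eq:piece}
 |\Lambda[\Theta_l](B_1,\dots,B_4)|\le C2^{-l}\prod\|B_k\|_4 .
\end{equation}

Tile $\R$ by half-open intervals $I$ of length $2\rho$, and also by half-open
intervals $J$ of length $2^ls/\rho$. Let $I^*$ and $J^*$ be the unions of these
intervals with their two neighbours. If $x_1\in I$, $y_1\in J$ and
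$\Theta_l(X,Y)\ne0$, then $x_1'\in I^*$ and $y_1'\in J^*$. The form in
\eqref{eq:piece} therefore equals
$$
 \sum\nolimits_{I,J}\Lambda[\Theta_l]\big(P_IB_1Q_J,\ P_{I^*}B_2Q_J,\
 P_{I^*}B_3Q_{J^*},\ P_IB_4Q_{J^*}\big).
$$
We apply \eqref{eq:piece} to each term. Since $|I^*||J^*|=18\cdot2^ls$,
Lemma~\ref{lem:block} shows that an operator $T_s$ in one argument costs at most
$C2^{l/2}$. By \eqref{eq:pinch},
$\sum_{I,J}\|P_{I^*}AQ_{J^*}\|_4^4\le9\|A\|_4^4$. H\"older's inequality in
$(I,J)$ now gives $\langle\Theta_l\rangle_s\le C2^{-l/2}$, and we sum over $l$.
\qed

The next statement treats functions of the product $XY$ under conditions of
Mikhlin type.

\begin{lemma}\label{lem:Mikhlin}
Let $0<\delta\le s\le1$, $R=\log(\e/\delta)$ and $w(\omega)=s/(s+|\omega|)$.
Assume that $f\in C^2(\R)$ satisfies, for $j=1,2$,
\begin{equation}\label{eq:HM}
 |f(\omega)|\le Rw(\omega),\quad |f(\omega)-f(-\omega)|\le w(\omega),\quad
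 |f^{(j)}(\omega)|\le\frac{w(\omega)}{(\delta+|\omega|)^{j}} .
\end{equation}
Then $\langle f(XY)\rangle_s\le CR$.
\end{lemma}

\proof Fix a smooth function $\zeta$ equal to $1$ on $[-1,1]$ and supported in
$[-2,2]$. Put $\rho_u=2^{1-u}$, $\zeta_u=\zeta(X/\rho_u)$ and $f_u=f(\rho_uY)$.
Let $M$ be the least integer with $\rho_M\le\delta$, so that $1\le M\le CR$.
For $|X|\le2$ we have $\zeta_0=1$, and summation by parts gives
\begin{align*}
 f(XY)={}&\zeta_0f_0+\sum_{u=1}^M\zeta_u\,(f_u-f_{u-1})\\
 &+\sum_{u=0}^{M-1}(\zeta_u-\zeta_{u+1})\big(f(XY)-f_u\big)
 +\zeta_M\big(f(XY)-f_M\big).
\end{align*}
By \eqref{eq:HM} we have $|\omega^jf^{(j)}(\omega)|\le w(\omega)$ for $j=1,2$, and
$|f(\omega)-f(\omega')|\le Cw(\omega)$ if $|\omega|/2\le|\omega'|\le2|\omega|$.
The function $\zeta_u-\zeta_{u+1}$ is supported in $\rho_u/2\le|X|\le2\rho_u$.
It follows that each term of the two sums satisfies the hypotheses of
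Lemma~\ref{lem:bump} with $\rho=\rho_u$, up to a factor $C$.

The same holds for the last term with $\rho=\rho_M$. Indeed, on its support
$|XY|\le4\delta$, while $|f^{(j)}|\le\delta^{-j}$ and $w(\rho_MY)\ge1/3$. The
first term satisfies the hypotheses with $\rho=2$, up to a factor $CR$. The
total is at most $C(R+M)\le CR$. \qed

The following functions satisfy \eqref{eq:HM} up to a factor $C$:
\begin{equation}\label{eq:examples}
 \int_c^{c'}\frac{\d t}{t+\ii\omega}\quad(\delta\le c\le c'\le4s),\qquad
 \Big(\frac{s}{t+\ii\omega}\Big)^k\quad(t\ge s,\ k=1,2).
\end{equation}
For the first one, the three quantities in \eqref{eq:HM} are bounded by
$$
 C\int_\delta^{4s}\frac{\d t}{t+|\omega|},\qquad
 \int_0^{4s}\frac{2|\omega|\,\d t}{t^2+\omega^2},\qquad
 C\int_\delta^{4s}\frac{\d t}{(t+|\omega|)^{j+1}},
$$
and one considers $|\omega|\le s$ and $|\omega|>s$ separately. For the second
one, the derivative of order $j=0,1,2$ is at most
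$Cw(\omega)(s+|\omega|)^{-j}$.

\bigskip
{\bf 4. Proof of Theorem \ref{thm:log}.}

We have $L_a(\D)=\int_a^1T_s\,\d s/s$. For $s\ge1$ the operators $T_s$ are
uniformly bounded on $S^4$ by Lemma~\ref{lem:block}, which settles the case
$a\ge1$. Now let $0<\delta<1$, $R=\log(\e/\delta)$ and
$$
 N=\sup\nolimits_{\delta\le a\le1}\|L_a(\D)\|_{S^4\to S^4}.
$$
This number is finite because the index families are finite. We shall prove
\begin{equation}\label{eq:boot}
 N^4\le C\,(RN^3+R^2N^2).
\end{equation}
This implies $N\le CR$, and hence the theorem.

Fix $a\in[\delta,1]$ and $A$ with $\|A\|_4=1$, and let $B=L_a(\D)A$. Put
\begin{align*}
 z_1&=s_1+\ii\eta(x,y),& z_2&=s_2-\ii\eta(x',y),\\
 z_3&=s_3+\ii\eta(x',y'),& z_4&=s_4-\ii\eta(x,y').
\end{align*}
Then
$$
 \|B\|_4^4=\int_{[a,1]^4}\sum_{x,x',y,y'}
 \frac{A_{xy}\overline{A_{x'y}}A_{x'y'}\overline{A_{xy'}}}{z_1z_2z_3z_4}\,
 \d s_1\cdots\d s_4 .
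$$
The Leibniz rule \eqref{eq:Leibniz} says that
$z_1+\dots+z_4=s_1+\dots+s_4+\ii XY$. Consequently
$$
 \frac1{z_1z_2z_3z_4}=\frac1{s_1+\dots+s_4+\ii XY}
 \sum_{k=1}^4\prod_{l\ne k}\frac1{z_l}.
$$
Exchanging $x$ with $x'$, or $y$ with $y'$, and permuting the $s_k$
accordingly, we see that the contributions of $k=2,4$ are complex conjugate to
those of $k=1,3$, and that the latter two are equal. In the term $k=1$ we
integrate in $s_1$ and obtain
\begin{equation}\label{eq:Cotlar}
 \|B\|_4^4=4\re\int_{[a,1]^3}\Lambda[m_{s_2+s_3+s_4}]
 (A,T_{s_2}A,T_{s_3}A,T_{s_4}A)\,\frac{\d s_2\,\d s_3\,\d s_4}{s_2s_3s_4}.
\end{equation}
Here $m_\sigma(\omega)=\int_a^1(t+\sigma+\ii\omega)^{-1}\d t$, and functions of
one variable inside $\Lambda$ are evaluated at $\omega=XY$. We split
$$
 m_\sigma=L_a+q_\sigma,\qquad
 q_\sigma(\omega)=\int_1^{1+\sigma}\frac{\d t}{t+\ii\omega}
 -\int_a^{a+\sigma}\frac{\d t}{t+\ii\omega}.
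$$

The contribution of $L_a$ to the integral in \eqref{eq:Cotlar} is
$\Lambda[L_a](A,B,B,B)$. By \eqref{eq:examples} and Lemma~\ref{lem:Mikhlin}
with $s=1$, its modulus is at most $CRN^3$.

For the other part, let primes denote derivatives in $\sigma$. If $a\le s\le1$
and $s\le\sigma\le3s$, then $q_\sigma$, $sq_\sigma'$ and $s^2q_\sigma''$ are
linear combinations or integrals, with bounded total weight, of the functions
\eqref{eq:examples}. Lemma~\ref{lem:Mikhlin} therefore gives
\begin{equation}\label{eq:q}
 \langle q_\sigma\rangle_s+s\langle q_\sigma'\rangle_s
 +s^2\langle q_\sigma''\rangle_s\le CR .
\end{equation}
Divide the cube $[a,1]^3$ into three parts according to which variable is the
largest. We treat the part where this is $s_2=s$. The other two are identical,
since $\langle\cdot\rangle_s$ allows $T_s$ in any position. For
$s_3,s_4\in[a,s]$ write
\begin{align*}
 q_{s+s_3+s_4}=q_{s+2a}&+\int_a^{s_3}q'_{s+a+t}\,\d t
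 +\int_a^{s_4}q'_{s+a+r}\,\d r\\
 &+\int_a^{s_3}\!\!\int_a^{s_4}q''_{s+t+r}\,\d r\,\d t .
\end{align*}
All subscripts lie in $[s,3s]$. For $a\le t\le s$ put
$$
 B_t=\int_t^sT_rA\,\frac{\d r}r=L_t(\D)A-L_s(\D)A,\qquad \|B_t\|_4\le2N .
$$
By Fubini's theorem, the integral in $s_3$ and $s_4$ equals
\begin{align*}
 &\Lambda[q_{s+2a}](A,T_sA,B_a,B_a)
 +\int_a^s\Lambda[q'_{s+a+t}](A,T_sA,B_t,B_a)\,\d t\\
 &\qquad+\int_a^s\Lambda[q'_{s+a+r}](A,T_sA,B_a,B_r)\,\d r\\
 &\qquad+\int_a^s\!\!\int_a^s\Lambda[q''_{s+t+r}](A,T_sA,B_t,B_r)\,\d r\,\d t .
\end{align*}
By \eqref{eq:q}, each of these four terms is at most $CRN^2$ in modulus. The
remaining integration against $\d s/s$ over $[a,1]$ gives a factor at most $R$.
Thus $\|B\|_4^4\le C(RN^3+R^2N^2)$. Taking the supremum over $A$ and $a$ proves
\eqref{eq:boot}. \qed

\bigskip
{\bf 5. Proof of Theorem \ref{thm:main}.}

By \eqref{eq:interp} it is enough to consider $p=4$. Fix a smooth
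non-increasing function $\chi$ on $\R$ which equals $1$ on $(-\infty,1]$ and
$0$ on $[2,\infty)$. For $R\ge1$ and $t\in\R$ set
$$
 \psi_R(t)=-\frac1R\int_\R\chi'\Big(\frac\sigma R\Big)
 \frac{\e^{2\sigma}}{\e^{2\sigma}+t^2}\,\d\sigma .
$$
This is an average over $R\le\sigma\le2R$, so that
\begin{equation}\label{eq:psi}
 \frac{\e^{2R}}{\e^{2R}+t^2}\le\psi_R(t)\le\frac{\e^{4R}}{\e^{4R}+t^2}.
\end{equation}

\begin{lemma}\label{lem:vectors}
Let $\kappa\ge1$. On the set of pairs of vectors $W,V\in\R^3$ with lengths in
$[\e^{-\kappa R},\e^{\kappa R}]$, the kernel $\psi_R(V\cdot W)$ has norm
$\|\cdot\|_{(4)}$ at most $C\kappa^2$.
\end{lemma}

\proof For any two unit vectors there is an orthonormal basis $e_1,e_2,e_3$
such that the first vector makes an angle at most $\pi/4$ with $e_1$, and the
second an angle at most $\pi/4$ with $e_3$. Partition the unit sphere into
finitely many sets of diameter at most $1/5$. It suffices to let the directions
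of $V$ and of $W$ each range over one such set. In suitable orthonormal
coordinates we then have $|V_1|\ge|V|/2$ and $|W_3|\ge|W|/2$. Hence
$$
 V\cdot W=4V_1W_3\,\eta(x,y),\quad
 x=\Big(\frac{W_2}{2W_3},\frac{W_1}{4W_3}\Big),\quad
 y=\Big(\frac{V_2}{2V_1},\frac{V_3}{4V_1}\Big),
$$
with $|x_1|,|y_1|\le1$. Put $\tau=\log|2V_1|+\log|2W_3|$, so that
$|\tau|\le4\kappa R$. We have
$\partial_\sigma\re L_{\e^\sigma}(\eta)=-\e^{2\sigma}/(\e^{2\sigma}+\eta^2)$.
Shifting $\sigma$ by $\tau$ and integrating by parts, we get
$$
 \psi_R(V\cdot W)=-\frac1{R^2}\int_{|\sigma|\le6\kappa R}
 \chi''\Big(\frac{\sigma+\tau}R\Big)\,\re L_{\e^\sigma}(\eta)\,\d\sigma .
$$
Since $\tau$ is the sum of a function of $V$ and a function of $W$, Fourier
inversion for $\chi''\in C_c^\infty(\R)$ shows that the first factor has norm at
most $C$. The second has norm at most $C\kappa R$ by Theorem~\ref{thm:log}.
Integration in $\sigma$ finishes the proof. \qed

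Let $d(x,y)$ be the Euclidean length of the vector of logarithms of the
singular values of $x^{-1}y$. Up to normalisation this is the Riemannian
distance between $xK$ and $yK$ in $G/K$, and
$$
 \log\|g^{\pm1}\|\le d(1,g)\le3\log\|g\| .
$$
We write $\mathcal B_r=\{g\in G:d(1,g)\le r\}$. Using the normalised measure on
the unit sphere, define
$$
 \Phi_R(g)=\int_{\mathbb S^2}\int_{\mathbb S^2}\psi_R(gv\cdot v')\,\d v'\,\d v .
$$
By \eqref{eq:psi}, $0\le\Phi_R\le1$ and $\Phi_R\to1$ uniformly on compact sets.
For fixed $v,v'$ we have $x^{-1}yv\cdot v'=yv\cdot(x^{-1})^{\mathsf T}v'$. Thus
Lemma~\ref{lem:vectors} and averaging give
\begin{equation}\label{eq:ball}
 \|\Phi_R(x^{-1}y)\|_{(4)}\le C\kappa^2\qquad\text{on }
 \mathcal B_{\kappa R}\times\mathcal B_{\kappa R}.
\end{equation}

We next pass to compact support. For fixed $v$, the variable $gv\cdot v'$ is
uniformly distributed on $[-|gv|,|gv|]$. By \eqref{eq:psi}, the inner integral
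in $\Phi_R$ is at most
$\min(1,C\e^{2R}/|gv|)\le C(\e^{2R}/|gv|)^{1/2}$. Moreover
$|gv|\ge\|g\|\,|v\cdot v_0|$ for a unit vector $v_0$ depending on $g$.
Integration in $v$ gives
$$
 \Phi_R(g)\le C\big(\e^{2R}/\|g\|\big)^{1/2}.
$$
The Haar measure of $S\subset G$ is proportional to the Lebesgue measure of the
cone $\{tg:g\in S,\ 0<t\le1\}$ in $\R^9$. So $\{\|g\|\le T\}$ has measure at
most $CT^9$, and a dyadic decomposition yields
\begin{equation}\label{eq:tail}
 \int_{\|g\|>\e^{4R}}\Phi_R(g)^{40}\,\d g\le C\e^{40R}\e^{-44R}=C\e^{-4R}.
\end{equation}
Fix a continuous function $h\ge0$ with integral $1$ and support in
$\mathcal B_1$, and put
$$
 \phi_R=\big(\Phi_R^{20}\,\mathbf 1_{\{\|g\|\le\e^{4R}\}}\big)*h .
$$
This function lies in $L^2*L^2\subset A(G)$, is supported in $\mathcal B_{13R}$,
and tends to $1$ uniformly on compact sets. By \eqref{eq:tail},
$$
 \|\Phi_R^{20}*h-\phi_R\|_{A(G)}\le C\e^{-2R}\|h\|_{L^2}.
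$$
The kernel of $\Phi_R^{20}*h$ is an average of the kernels
$\Phi_R(x^{-1}yk^{-1})^{20}$ with $k\in\mathcal B_1$. Therefore \eqref{eq:ball}
and submultiplicativity imply
\begin{equation}\label{eq:local}
 \|\phi_R(x^{-1}y)\|_{(4)}\le C\kappa^{40}\qquad\text{on }
 \mathcal B_{\kappa R}\times\mathcal B_{\kappa R},\quad\kappa\ge1 .
\end{equation}
By left invariance, the same bound holds on
$g\mathcal B_{\kappa R}\times g\mathcal B_{\kappa R}$ for every $g\in G$.

It remains to remove the restriction to a ball. Lang and Schlichenmaier
\cite{LaS} proved that homogeneous Hadamard manifolds have finite Nagata
dimension. For $G/K$ this means that there are constants $n$ and $c$ with the
following property. For every $r>0$ the space has a covering by sets of diameter
at most $cr$, such that no set of diameter at most $r$ meets more than $n+1$ of
them.

Take $r=26R$, pull the covering back to $G$, and shrink it to a partition
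$(U_i)$. Let $U_i^+$ consist of the points within distance $13R$ of some point
of $U_i$. Every point of $G$ lies in at most $n+1$ of the sets $U_i^+$. Each
$U_i^+$ is contained in a left translate of $\mathcal B_{\kappa R}$, where
$\kappa=26c+13$.

Let $A$ be a matrix indexed by finite families in $G$, and let
$B=(\phi_R(x^{-1}y)A_{xy})$. Denote by $P_i$ the projection onto the rows in
$U_i$. The non-zero columns of $P_iB$ lie in $U_i^+$, so \eqref{eq:local} gives
$\|P_iB\|_4\le C\|P_iA\|_4$. Each entry of $B^*B=\sum_iB^*P_iB$ receives
contributions from at most $n+1$ terms. Using \eqref{eq:pinch}, we conclude that
$$
 \|B\|_4^4=\|B^*B\|_2^2\le(n+1)\sum\nolimits_i\|P_iB\|_4^4
 \le C\sum\nolimits_i\|P_iA\|_4^4\le C\|A\|_4^4 .
$$
Thus $\|\phi_R\|_{(4)}\le C$ for all $R\ge1$. \qed

\bigskip
{\bf 6. Discussion.} 1.
De Laat and de la Salle \cite{dLS} proved that, for each $p\ne2$, the group
$\SL_n(\R)$ and its lattices fail $\AP$ once $n$ is large. For $4/3\le p\le4$,
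$p\ne2$, Corollary~\ref{cor:main} now shows that this property does separate
$\SL_3(\Z)$ from $\SL_n(\Z)$ with $n$ large.

2. For a discrete group, $\AP$ is necessary for the completely bounded
approximation property of the noncommutative $L^p$-space of its von Neumann
algebra \cite{LS}. We do not prove this stronger property for $\SL_3(\Z)$, and
we draw no conclusion about isomorphisms of group von Neumann algebras. It would
require bounds for Fourier multipliers, and these do not follow from Schur
bounds on non-amenable groups \cite{GPPW,Arh}. Our argument passes through a
partition of $G$ which is not invariant.

3. The link between multipliers on $\SL_3(\R)$ and kernels of the form
$F(v\cdot v')$ on the sphere is the basis of the negative result in \cite{LS}.
Its relation to Besicovitch sets is developed in \cite{PST,Sa2}, following
Fefferman \cite{F71}. In view of these obstructions one cannot expect to prove
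Theorem~\ref{thm:log} by bounding each $T_s$ separately. In \eqref{eq:Cotlar},
one of the four resolvents is removed by the Leibniz rule. Among the other
three, the one with the largest parameter is estimated on blocks where it is
bounded, and the last two are integrated back into logarithms.

4. The device of bounding an $L^4$ norm by lower powers of itself, as in
\eqref{eq:boot}, is due to Cotlar \cite{Cot}; see \cite{MR} for a noncommutative
version. The use of a factorisation such as \eqref{eq:Leibniz} in $L^4$ goes back
to the work of Fefferman \cite{F73} and C\'ordoba \cite{Cor} on planar
Bochner--Riesz means. Lai \cite{Lai} proved the operator-valued Bochner--Riesz
theorem in the plane. Those estimates allow a loss which grows as the scale
shrinks, whereas Theorem~\ref{thm:main} needs the loss-free bound of
Theorem~\ref{thm:log}. Localisation by coverings of bounded multiplicity is a
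standard tool of coarse geometry.

5. For $\SL_n(\R)$ the right-hand side of \eqref{eq:Leibniz} becomes a scalar
product in $\R^{n-2}$. Lemma~\ref{lem:Mikhlin} uses that it is a product of two
real numbers, and we make no claim for $n\ge4$.

\end{document}
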